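\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Mh}{\widehat{\mathcal M}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bin}{Bin}

\title{\bf Lossless Stability Analysis of Black-box\\ Switched Linear Systems in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
How much is lost when the stability of a switched linear system must be certified from random snapshots instead of a model? The known probabilistic bounds on the joint spectral radius carry a correcting factor, which approaches $1$ only after exponentially many observations in the dimension. We show that this factor can be removed. For any system with at most $m$ modes in dimension $n$, and with unobserved switching, $n(m\log n)^{O(1)}\log\frac{2}{1-\beta}$ observations and polynomially many arithmetic operations yield the exact white-box bounds with confidence $\beta$. Nothing is assumed on the norms, conditioning or separation of the modes. The main tool is a polynomial-time algorithm for noiseless mixtures of linear regressions. We also treat small measurement noise, and show that $\Theta(m(n+\log\frac1{1-\beta}))$ one-step observations are necessary and sufficient when computation is unrestricted.
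\end{abstract}

\section{Introduction}
Many engineered systems are easy to run and hard to model. One would like to certify their stability from recorded behavior alone. A basic test case is the switched linear system
\begin{equation}\label{eq:sys}
x_{k+1}=A_{\tau(k)}x_k,\qquad A_{\tau(k)}\in\M\subset\R^{n\times n},
\end{equation}
where neither the set $\M$ of at most $m$ modes nor the switching sequence $\tau$ is known. This system is stable under arbitrary switching exactly when its joint spectral radius (JSR) $\rho(\M)$ is less than $1$.

Kenanian, Balkan, Jungers and Tabuada \cite{KBJT} bounded the JSR, with prescribed confidence, from $N$ random traces. They fit a quadratic Lyapunov function to the traces, and then inflate its contraction rate by a factor derived from the measure of a spherical cap. Later work sharpened the underlying scenario bound \cite{BJW}, and brought in sensitivity analysis and sums of squares \cite{RWJ}, noise and constrained switching \cite{BWJ}, and adaptive sampling \cite{VBJ25}. Most recently, Vuille, Berger and Jungers \cite{VBJ26} gave guarantees for a model supplied by any identification method and validated on held-out data. Their bound still contains the spherical cap factor. As we recall in Remark~\ref{rem:exp}, keeping this factor bounded takes $e^{\Omega(n)}$ observations. \emph{Can one match the white-box bound with data and computation polynomial in both $n$ and $m$?}

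Exact data determine the modes, but finding them is the difficulty. Switching regression is NP-hard on worst-case data \cite{Lauer}, the algebraic method of \cite{Vidal} manipulates polynomials of degree $m$, and the convex relaxation of \cite{Bako} needs conditions on the data. With random initial states, each row of \eqref{eq:sys} is a noiseless \emph{mixture of linear regressions}. Without non-degeneracy assumptions, the running time for that problem has been brought from exponential in $m$ \cite{LiLiang} to subexponential \cite{CLS}, and then to quasi-polynomial \cite{DK20}. Diakonikolas and Kane \cite{DK24} estimate the density of such a mixture in polynomial time when the noise level $\sigma$ is bounded \emph{below}. Their exponent grows as $\sigma^{-2}$, and they leave the removal of this dependence open. To our knowledge, no polynomial algorithm was known in the noiseless case.

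We give such an algorithm and use it to answer the question positively. With the sampling model of \cite{KBJT}, it recovers $\M$ exactly, in polynomial time, from a number of observations nearly linear in $n$. Its cost depends only on $n$, $m$ and the confidence level. The resulting bound on the JSR has no correcting factor and no condition number. The exponents in our polynomials are large, so this is a complexity result rather than a practical method.

Several ingredients come from earlier work. Moving a guess towards a regressor by examining the residuals, and doing so in the Fourier domain, are ideas of \cite{LiLiang,CLS}. The iterated projection of moment tensors is due to Liu and Li \cite{LiuLi} and was generalized in \cite{DK24}; Zhou \cite{Zhou} implements it with complexified covariates, as we do. Rounding by Gaussian contractions goes back to \cite{BKS}. The closest scheme to our Section~\ref{sec:partial} is that of Diakonikolas, Diakonikolas, Wang and Zarifis \cite{DDWZ} for sums of ReLUs, which also lists coarse directions, tests them and prunes them. What we add is a refinement step for regression mixtures that works at every center and scale, whatever the other modes are, and a way to skip empty scales, which gives exact recovery with no separation parameter.

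Section~\ref{sec:prelim} states the problem. Section~\ref{sec:lower} gives an almost sure lower bound on the JSR, and Section~\ref{sec:upper} proves the upper bound, our main result. Section~\ref{sec:further} treats sample optimality and noise, and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Throughout, $n,m\ge2$, and all constants hidden in $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\mathbb S$ for the unit sphere of $\R^n$. The Hausdorff distance between finite sets is $d_{\mathcal H}$; for sets of matrices it is taken in the Frobenius norm. We set $d=n(n+1)/2$. A standard normal variable $g$ satisfies
\begin{equation}\label{eq:gauss}
\Pb(|g|<a)\le a,\qquad \Pb(|g|>a)\le 1/a\qquad(a>0).
\end{equation}

We count operations in the real-number model. Arithmetic, comparisons, elementary functions and random draws have unit cost, and a symmetric eigendecomposition has polynomial cost. Probabilities refer to both the data and the draws made by the algorithm.

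\subsection{Stability of Switched Linear Systems}
Let $\M^l$ be the set of products of $l$ modes. The JSR is $\rho(\M)=\lim_{l\to\infty}\max_{\mathbf A\in\M^l}\|\mathbf A\|^{1/l}$. The \emph{white-box bound} of horizon $l$ is
\[
\gamma_l(\M)=\inf\{\gamma>0:\ \exists P\succ0\ \ \forall\mathbf A\in\M^l,\ \ \mathbf A^TP\mathbf A\preceq\gamma^{2l}P\}.
\]
When $\M$ is known, it is computed by semidefinite programming and bisection. Both $\rho$ and $\gamma_l$ are monotone under inclusion, and we set them to $0$ on the empty set.

\begin{theorem}[{\cite[Prop.~2.8 and Thm.~2.11]{Jungers}}, applied to $\M^l$]\label{thm:white}
For every finite set $\M$ and every $l\ge1$, we have $n^{-1/(2l)}\gamma_l(\M)\le\rho(\M)\le\gamma_l(\M)$.
\end{theorem}

\subsection{Problem Formulation}
We observe a sample $\omega_N$ of $N$ independent pairs $(x_i,A_{j_i}x_i)$. The state $x_i$ is uniform on $\mathbb S$. The index $j_i$ is hidden and independent of $x_i$, and each element of $\M$ is drawn with probability at least $1/m$, where $m$ is known. This includes the model of \cite{KBJT}, since we may keep only the first step of each trace. By Markov's inequality for the waiting time, each mode satisfies
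\begin{equation}\label{eq:wait}
\Pb(\text{the mode occurs fewer than $q$ times in $N$ draws})\le qm/N .
\end{equation}

The main theorem of \cite{KBJT} states that, from $N\ge d+1$ traces of length $l$ and with probability at least $\beta$,
\begin{equation}\label{eq:old}
\rho(\M)\le(1+\eta)\,\gamma^*(\omega_N)\,/\,\delta^{1/l}.
\end{equation}
Here $\eta>0$, and $\gamma^*(\omega_N)$ is the best quadratic contraction rate on the sampled traces. The factor $\delta$ is such that $\{x\in\mathbb S:|e_1^Tx|>\delta\}$ has measure $\varepsilon_Nm^l\kappa$. The number $\kappa\ge1$ measures the conditioning of the fitted form, and $\varepsilon_N$ solves $\Pb(\Bin(N,\varepsilon_N)>d)=\beta$. The proof of \eqref{eq:old} certifies a quadratic form with that rate, so $\gamma_l(\M)$ is the best value it can certify.

\begin{remark}\label{rem:exp}
Markov's inequality gives $\varepsilon_N\ge\beta(d+1)/N$, and a cap $\{e_1^Tx\ge\delta\}$ has measure at most $e^{-n\delta^2/2}$ \cite[Lemma~2.2]{Ball}. Hence \eqref{eq:old} is finite only if $N>\beta(d+1)m^l$, and it reaches a given $\delta$ only if
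\[
N\ge\tfrac12\beta(d+1)m^l\,e^{n\delta^2/2}.
\]
In \cite{VBJ26} the same cap function is evaluated at a measure of at least $\beta/N$, so the same exponential appears. A better analysis of $\gamma^*$ cannot avoid it. Indeed, for $\M=\{e_1e_1^T\}$ and $l=1$ we have $\rho=1$ and $\gamma^*(\omega_N)\le\max_i|e_1^Tx_i|$. For fixed $\delta$, the inequality $\rho\le\gamma^*/\delta$ then has probability at most $2Ne^{-n\delta^2/2}$.
\end{remark}

\begin{problem}\label{pb:main}
Given $\beta\in[0,1)$, compute from $\omega_N$ a bound that equals $\gamma_l(\M)$ with probability at least $\beta$. The number of observations, and the work beyond the white-box semidefinite program, should be polynomial in $n$ and $m$, uniformly in $\M$.
\end{problem}

Our solution has the following outline.

\begin{algo}[Lossless upper bound]\label{alg}\ \\
\textbf{Input:} the sample $\omega_N$, the integers $m,l$ and the confidence $\beta$.\\
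\textbf{Repeat} $\lceil\log_2\frac2{1-\beta}\rceil$ times, on disjoint parts of the sample:

draw a Gaussian vector $u\in\R^n$;

compute at most $m$ candidates for the vectors $A^Tu$, $A\in\M$ (Theorem~\ref{thm:scalar});

use the candidates to group fresh pairs by mode, and solve for the matrices.

\noindent\textbf{Output:} the set $\Mh$ of matrices found, and the bound $\gamma_l(\Mh)$.
\end{algo}

\section{An Almost Sure Lower Bound}\label{sec:lower}
We first show that a proposed mode can be checked on the data. This is an elementary form of the identifiability that underlies \cite{Vidal,Bako}.

\begin{definition}
A matrix $A$ is \emph{confirmed} if $Ax_i=A_{j_i}x_i$ for at least $n+1$ indices $i$.
\end{definition}

\begin{theorem}\label{thm:lower}
Almost surely, the confirmed matrices are exactly the modes drawn at least $n+1$ times. In particular, every set $\Mh$ of confirmed matrices satisfies $\rho(\M)\ge n^{-1/(2l)}\gamma_l(\Mh)$ for all $l$.
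\end{theorem}
\begin{proof}
Fix $n+1$ indices, say $1,\dots,n+1$, and condition on their modes $B_1,\dots,B_{n+1}$. Almost surely $x_1,\dots,x_n$ form a basis, so a unique matrix $A$ fits the first $n$ pairs. This matrix is independent of $x_{n+1}$, and proper subspaces have measure zero. Thus, almost surely, $Ax_{n+1}=B_{n+1}x_{n+1}$ forces $A=B_{n+1}$. In that case $B_ix_i=B_{n+1}x_i$ for all $i$, which almost surely forces $B_i=B_{n+1}$. There are finitely many choices of indices, and a mode drawn $n+1$ times is clearly confirmed. The inequality follows from $\Mh\subset\M$ and Theorem~\ref{thm:white}.
\end{proof}

\section{A Lossless Probabilistic Guarantee}\label{sec:upper}
Multiply each observed pair by the norm of an independent standard Gaussian vector of $\R^n$, and project its second member on a vector $u$. This gives independent copies of
\begin{equation}\label{eq:scalar}
(x,y),\qquad x\sim\mathcal N(0,I_n),\qquad y=w_J^Tx,
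\end{equation}
where $w_j=A_j^Tu$ and $J$ is independent of $x$. Until Section~\ref{sec:main} we study \eqref{eq:scalar} for an arbitrary set $W=\{w_j\}\subset\R^n$ whose elements have probabilities $p_j\ge1/m$. A finite set $V$ is an \emph{$r$-cover} if
\[
R(V):=\max_{w\in W}\dist(w,V)\le r.
\]

\begin{definition}
A procedure is \emph{efficient} if, for any prescribed $\theta\in(0,\frac12]$, it uses $n(m/\theta)^{O(1)}$ observations and $(nm/\theta)^{O(1)}$ operations, and meets its specification with probability at least $1-\theta$.
\end{definition}

Every call uses fresh observations, so its inputs may be treated as deterministic. A run that exceeds a stated size bound or meets an undefined operation is stopped, returns $\{0\}$, and counts as a failure.

\subsection{A Partial Localization of the Modes}\label{sec:partial}
The key step replaces one ball by polynomially many balls that are smaller by a constant factor.

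\begin{proposition}\label{prop:list}
Let $\lambda=(1-2^{-10})^{1/2}$. There is an efficient procedure that, given $v\in\R^n$ and $r>0$, returns a list of $(m/\theta)^{O(1)}$ points such that every $w\in W$ with $\|w-v\|\le r$ lies within $\lambda r$ of the list.
\end{proposition}

We prove Proposition~\ref{prop:list} in the Appendix. To iterate it, we need to discard the useless points of the list.

\begin{lemma}\label{lem:test}
There is an efficient test that, given $v$ and $r>0$, accepts if $\dist(v,W)\le r$ and rejects if $\dist(v,W)>2r$.
\end{lemma}
\begin{proof}
Let $t=\sqrt{2\log(4m)}/r$. Then
\[
F:=\E\cos\big(t(y-v^Tx)\big)=\sum_jp_j\,(4m)^{-\|w_j-v\|^2/r^2}.
\]
In the first case $F\ge1/(4m^2)$, and in the second $F\le(4m)^{-4}$. By Chebyshev's inequality, $O(m^4/\theta)$ observations estimate $F$ within $1/(16m^2)$. Accept if the estimate is at least $1/(8m^2)$.
\end{proof}

\begin{corollary}\label{cor:zoom}
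Given $r>0$, an $r$-cover $V$ with $|V|\le m$, and an integer $h\ge1$, one can compute with probability at least $1-\theta$ a set $V'$ such that
\[
|V'|\le m,\qquad d_{\mathcal H}(V',W)\le2^{-h}r.
\]
This takes $n(mh/\theta)^{O(1)}$ observations and $(nmh/\theta)^{O(1)}$ operations.
\end{corollary}
\begin{proof}
It is enough to treat $h=1$, and then to iterate with $\theta/h$ in place of $\theta$. Let $G$ be the least integer with $\lambda^G\le1/10$, an absolute constant. Apply Proposition~\ref{prop:list} to each point of $V$ with radius $r$, then to each resulting point with radius $\lambda r$, and so on for $G$ generations. In each generation only one call per element of $W$ has to succeed, so we use the failure probability $\theta/(2mG)$. With probability at least $1-\theta/2$ we obtain an $r'$-cover of size $(m/\theta)^{O(1)}$, where $r'=r/10$.

Test all its points at radius $r'$ by Lemma~\ref{lem:test}, with total failure probability $\theta/2$. The accepted points still form an $r'$-cover, and each lies within $2r'$ of $W$. Choose greedily a maximal subset $V'$ of them with mutual distances greater than $4r'$. No two points of $V'$ lie within $2r'$ of the same $w$, so $|V'|\le m$. By maximality, $V'$ is a $5r'$-cover, and $5r'=r/2$.
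\end{proof}

Corollary~\ref{cor:zoom} never reaches $W$ exactly. Moreover, the time it takes to distinguish two modes grows as they get closer. This leaves a second question.

\begin{problem}\label{pb:exact}
Can $W$ be reached in a number of steps that depends only on $n$ and $m$?
\end{problem}

\subsection{An Exact Localization of the Modes}
The set $W$ has fewer than $m^2$ mutual distances, so only few scales matter. The next lemma finds the current scale, and jumps to the following one by solving a linear system. Put
\[
N_0=\lceil4nm/\theta\rceil,\qquad H=8N_0/\theta,\qquad K=3H^2 .
\]

\begin{lemma}\label{lem:jump}
There are efficient procedures for the following tasks.
\begin{itemize}
\item[(a)] Given $V$ with $1\le|V|\le m$, return $r$ with $R(V)\le r\le KR(V)$.
\item[(b)] Given $v$ and $\varepsilon>0$, return a point $v'$ which always satisfies $\|v'-v\|\le(K+1)\varepsilon$, and which has the following property. Fix $w\in W$ and $\Delta\in[0,\varepsilon]$, both unknown to the procedure. Suppose that $\|w-v\|\le\varepsilon$, and that every $w_j$ satisfies $\|w_j-w\|\le\Delta$ or $\|w_j-w\|\ge K\varepsilon$. Then $\|v'-w\|\le K\Delta$ with probability at least $1-\theta$.
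\end{itemize}
\end{lemma}
\begin{proof}
Each procedure uses $N_0$ observations.

(a) Let $Z=\max_i\min_{v\in V}|y_i-v^Tx_i|$, and return $r=3mZ/\theta$. By \eqref{eq:wait}, a fixed $w$ attaining $R(V)$ is drawn, except with probability $\theta/3$. At its first occurrence, \eqref{eq:gauss} shows that all $|V|$ residuals are at least $\theta R(V)/(3m)$, except with probability $\theta/3$. This gives $r\ge R(V)$. Next, $\E Z\le N_0R(V)$, so $Z\le3N_0R(V)/\theta$ except with probability $\theta/3$. This gives $r\le9mN_0R(V)/\theta^2\le KR(V)$.

(b) Take the first $n$ observations with $|y_i-v^Tx_i|\le2H\varepsilon$, and solve $x_i^Tv'=y_i$ on them. If this is not possible, or if $\|v'-v\|>(K+1)\varepsilon$, return $v$ instead.

Call an observation \emph{near} if $\|w_J-w\|\le\Delta$. Extend the sample to an infinite sequence, and let $X$ have as rows the states of the first $n$ near observations. This is a standard Gaussian matrix, independent of the labels. Write the corresponding outputs as $Xw+e$. Each of the following events fails with probability at most $\theta/4$.
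\begin{itemize}
\item At least $n$ of the first $N_0$ observations are near. This follows from \eqref{eq:wait}.
\item For all $i\le N_0$, the residual $|y_i-v^Tx_i|$ lies between $\|w_{J_i}-v\|/H$ and $H\|w_{J_i}-v\|$. This follows from \eqref{eq:gauss}.
\item $\|e\|\le4\sqrt n\,\Delta/\theta$, because $\E\|e\|^2\le n\Delta^2$.
\item $\|X^{-1}\|\le4n^{3/2}/\theta$. Indeed, the norm of column $i$ of $X^{-1}$ is the inverse of the distance from row $i$ of $X$ to the span of the other rows. That distance has the law of $|g|$, and \eqref{eq:gauss} applies with $a=\theta/(4n)$.
\end{itemize}
On these events, near observations have residual at most $2H\varepsilon$, and the others have residual at least $(K-1)\varepsilon/H>2H\varepsilon$. So the procedure selects the rows of $X$, and the solution satisfies
\[
\|v'-w\|=\|X^{-1}e\|\le16n^2\Delta/\theta^2\le K\Delta .
\]
It lies within $(K+1)\varepsilon$ of $v$, so it is the point returned.
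\end{proof}

We can now solve Problem~\ref{pb:exact}.

\begin{theorem}[Noiseless mixtures of linear regressions]\label{thm:scalar}
There is an algorithm that uses $n(m\log n)^{O(1)}$ observations of \eqref{eq:scalar} and $(nm)^{O(1)}$ operations, and returns a set $V$ with $|V|\le m$ such that $W\subset V$ with probability at least $3/4$.
\end{theorem}
\begin{proof}
\textit{i) The algorithm.} Set $\theta=1/(8m^3)$ and $h=\lceil\log_2(2K^3)\rceil=O(\log(nm))$. Start from $V=\{0\}$ and run $m^2$ phases. A phase first computes $r$ by Lemma~\ref{lem:jump}(a), and leaves $V$ unchanged if $r=0$. Otherwise it computes $V'$ by Corollary~\ref{cor:zoom}, and sets $\varepsilon=2^{-h}r$. It then applies Lemma~\ref{lem:jump}(b) to each point of $V'$, and replaces $V$ by the set $V''$ of results. The total cost is as claimed.

\textit{ii) One phase.} Let $0=\Delta_0<\Delta_1<\dots<\Delta_q$ be the distinct values of $\|w-w'\|$ for $w,w'\in W$, and let $\Delta_{q+1}=\infty$. Note that $q+1\le m^2$. We claim that, for $0\le i\le q$ and except with probability $(m+2)\theta$,
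\begin{equation}\label{eq:phase}
R(V)\le2K\Delta_{i+1}\text{ before a phase}\quad\Longrightarrow\quad R(V)\le2K\Delta_i\text{ after it.}
\end{equation}
Assume that Lemma~\ref{lem:jump}(a) and Corollary~\ref{cor:zoom} succeed. If $r=0$, then $R(V)=0$ and there is nothing to prove. Otherwise $V'$ is an $\varepsilon$-cover, and
\[
K\varepsilon\le\frac{r}{2K^2}\le\frac{R(V)}{2K}\le\Delta_{i+1}.
\]
If $\varepsilon<\Delta_i$, then no point moves by more than $(K+1)\varepsilon$, so $R(V'')\le(K+2)\varepsilon\le2K\Delta_i$. If $\varepsilon\ge\Delta_i$, choose for each $w\in W$ a point $v\in V'$ within $\varepsilon$ of it. Every distance in $W$ is at most $\Delta_i$ or at least $\Delta_{i+1}\ge K\varepsilon$. Thus Lemma~\ref{lem:jump}(b) applies with $\Delta=\Delta_i$, and gives $R(V'')\le K\Delta_i$ except with probability $m\theta$. This proves \eqref{eq:phase}.

\textit{iii) Conclusion.} The hypothesis of \eqref{eq:phase} holds initially with $i=q$. After $q+1$ phases we have $R(V)=0$, that is, $W\subset V$. All later phases find $r=0$ and change nothing. The total failure probability is at most $m^2(m+2)\theta\le1/4$.
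\end{proof}

\subsection{Main Theorem}\label{sec:main}
It remains to pass from the vectors $w_j$ to the matrices $A_j$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Consider any system \eqref{eq:sys}, any $\beta\in[0,1)$, and a sample of size
\[
N\ge n\,(m\log n)^C\log\frac2{1-\beta}.
\]
Algorithm~\ref{alg} computes a set $\Mh$ in at most $(nm)^C\log\frac2{1-\beta}$ operations. Almost surely $\Mh\subset\M$, and $\Mh=\M$ with probability at least $\beta$. Consequently, for all $l\ge1$ simultaneously,
\begin{equation}\label{eq:new}
\frac{\gamma_l(\Mh)}{\sqrt[2l]{n}}\ \le\ \rho(\M)\ \le\ \gamma_l(\Mh),
\end{equation}
where the left inequality holds almost surely and the right one with probability at least $\beta$.
\end{theorem}
\begin{proof}
Consider one repetition. The vectors $w_j=A_j^Tu$ of distinct modes are almost surely distinct. Theorem~\ref{thm:scalar} gives a set $V$ which contains all of them with probability at least $3/4$.

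Take $4(n+1)m^2$ fresh pairs. By \eqref{eq:wait}, every mode occurs at least $n+1$ times among them with probability at least $3/4$. For each $v\in V$, collect the pairs with $u^TA_{j_i}x_i=v^Tx_i$. Since $u$ and $V$ are independent of these pairs, the collected pairs are almost surely those with $w_{j_i}=v$. If there are at least $n+1$ of them, solve for the matrix that fits the first $n$, and add it to $\Mh$ if it fits the next one.

Only confirmed matrices are added, so $\Mh\subset\M$ almost surely by Theorem~\ref{thm:lower}. Each repetition adds every mode with probability at least $1/2$, independently of the others. Hence $\Pb(\Mh\ne\M)\le1-\beta$, and \eqref{eq:new} follows from Theorem~\ref{thm:white}.
\end{proof}

\begin{remark}
Compared with \eqref{eq:old}, the bound \eqref{eq:new} has $\eta=0$ and $\delta=1$ at a polynomial sample size. The quantities $\kappa$ and $m^l$ no longer affect the amount of data. The horizon $l$ only affects the size of the final semidefinite program, which is polynomial for fixed $l$. Any other white-box method may be applied to $\Mh$, with the same confidence.
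\end{remark}

\section{Sample Optimality and Noise}\label{sec:further}
\subsection{The Optimal Number of Observations}
If computation is free, one can list the set $\M_c$ of all confirmed matrices by examining every $n+1$ pairs. This uses the data optimally, up to a constant.

\begin{theorem}\label{thm:opt}
(a) If $N\ge m\max\{2n,\,8\log\frac{ld}{1-\beta}\}$, then $\gamma_l(\M_c)=\gamma_l(\M)$ with probability at least $\beta$.

(b) Let $\beta\ge3/4$. Consider a test that uses $N$ pairs and distinguishes $\rho(\M)=0$ from $\rho(\M)=2$, being correct with probability at least $\beta$ on every such system with $m$ equiprobable modes. Then $N\ge\frac m4\max\{2n,\,\log\frac1{1-\beta}\}$.
\end{theorem}
\begin{proof}
(a) We may assume $\gamma_l(\M)>0$. For $0<\gamma<\gamma_l(\M)$, the convex sets
\[
\{P\succ0:\ \operatorname{tr}P=1,\ \mathbf A^TP\mathbf A\preceq\gamma^{2l}P\},\qquad \mathbf A\in\M^l,
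\]
have empty intersection, and lie in an affine space of dimension $d-1$. By Helly's theorem, at most $d$ of them already have empty intersection. So some set $\M'$ of at most $ld$ modes has $\gamma_l(\M')\ge\gamma$. As $\M$ has finitely many subsets, one such set has $\gamma_l(\M')=\gamma_l(\M)$. Since $n\le N/(2m)$, Chernoff's bound shows that a given mode is drawn at most $n$ times with probability at most $e^{-N/(8m)}\le(1-\beta)/(ld)$. By Theorem~\ref{thm:lower}, $\M'\subset\M_c\subset\M$ with probability at least $\beta$.

(b) Let $A_j=j\,e_1e_2^T$ for $2\le j\le m$. Let $A_1=e_1w^T$ with $w=(a,sg)$, where $a\in\{0,2\}$, $s>0$ and $g\sim\mathcal N(0,I_{n-1})$. Multiplying these rank-one matrices shows that $\rho(\M)=a$.

Condition on the states and the labels, whose law does not depend on $a$. Suppose that mode $1$ is drawn at most $n-1$ times. Its outputs are then described by a vector $aX_1+sX'g$, where $X_1$ holds the first coordinates of the corresponding states and $X'$ the other coordinates. Almost surely $X'$ has full row rank. So the total variation distance between the laws of this vector for $a=0$ and $a=2$ tends to $0$ as $s\to\infty$. The test requires a distance of at least $2\beta-1$ between the two laws of the data. Dominated convergence therefore gives
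\[
\Pb(\Bin(N,1/m)\ge n)\ge2\beta-1 .
\]
Markov's inequality yields $N\ge mn/2$. Also $e^{-2N/m}\le(1-1/m)^N\le2(1-\beta)\le\sqrt{1-\beta}$, which yields the other bound.
\end{proof}

For $l=1$, both bounds have order $m(n+\log\frac1{1-\beta})$. At fixed confidence and for large $n$, part (a) gives the exact white-box bound before \eqref{eq:old} is even finite.

\subsection{Noisy Observations}
Suppose now that we observe $(x_i,A_{j_i}x_i+\nu_i)$ with $\|\nu_i\|\le\nu$. The triples $(x_i,j_i,\nu_i)$ are independent and identically distributed, but $\nu_i$ may depend on $(x_i,j_i)$. Write $\|A\|_P$ for the operator norm induced by $(x^TPx)^{1/2}$.

\begin{theorem}\label{thm:noise}
There is an absolute constant $C$ with the following property. Let $0<\varepsilon\le\Lambda$ be given, with $\|A\|\le\Lambda$ for all $A\in\M$ and $\nu\le\varepsilon(nm)^{-C}$. From $(nm\log\frac{2\Lambda}\varepsilon)^C\log\frac2{1-\beta}$ observations, and in time polynomial in that number, one can compute a set $\Mh$ such that $d_{\mathcal H}(\Mh,\M)\le\varepsilon$ with probability at least $\beta$. On this event, for every $P\succ0$,
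\[
\rho(\M)\le\max_{A\in\Mh}\|A\|_P+\varepsilon\sqrt{\lambda_{\max}(P)/\lambda_{\min}(P)} .
\]
\end{theorem}
\begin{proof}
Put $N_1=12m^2$, $H_1=24nmN_1$ and $\varepsilon'=\varepsilon/(9\sqrt nH_1^2)$. After rescaling, row $a$ of the system follows \eqref{eq:scalar} with $W_a=\{A_j^Te_a\}$, up to an error of at most $\nu\|x\|$ in $y$.

\textit{i) Rows.} Apply Corollary~\ref{cor:zoom} to each row, with $V=\{0\}$, $r=\Lambda$, $h=\lceil\log_2(\Lambda/\varepsilon')\rceil$ and $\theta=1/(12n)$. That procedure reads $y$ only through the factor $e^{\ii t(y-v^Tx)}$, in Lemma~\ref{lem:test} and in \eqref{eq:moment} below, and always with $t=O(\sqrt{\log m})/\varepsilon'$. The noise leaves the modulus of this factor equal to $1$, so the concentration bounds are unchanged. It moves the factor by at most $t\nu\|x\|$. Hence it shifts $F$ by at most $t\nu\sqrt n$. By Cauchy--Schwarz and \eqref{eq:var}, it shifts each entry of the expectation in \eqref{eq:moment} by at most $t\nu\sqrt n(4L)^s$, with $s\le L=O(\log m)$ as in the Appendix.

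Relative to the tolerances $1/(16m^2)$ and $\tau_s$ in \eqref{eq:tol}, the resulting errors are at most $(nm)^{O(1)}\nu/\varepsilon'$. For $C$ large this is at most $1/2$, and $\nu\le\varepsilon'$. Enlarging the batches by a constant factor halves the sampling errors, so all tolerances are met. With probability at least $11/12$, we obtain sets $V_a$ with $|V_a|\le m$ and $d_{\mathcal H}(V_a,W_a)\le\varepsilon'$ for all $a$.

\textit{ii) Matrices.} Take $N_1$ fresh rescaled pairs $(x,y)\in\R^n\times\R^n$. For each of them, form the matrix whose row $a$ is a point $v\in V_a$ minimizing $|y_a-v^Tx|$. By \eqref{eq:wait}, all modes occur with probability at least $11/12$. Let $w$ denote row $a$ of the mode that produced the pair. By \eqref{eq:gauss} and Markov's inequality, with probability at least $11/12$ we have
\[
\|x\|\le H_1,\qquad |(w-v)^Tx|\ge\|w-v\|/H_1
\]
for all pairs, all $a$ and all $v\in V_a$. Comparing the minimizer $v$ with a point of $V_a$ within $\varepsilon'$ of $w$ gives $\|w-v\|/H_1\le(\varepsilon'+2\nu)H_1$. So each matrix formed is within $3\sqrt nH_1^2\varepsilon'=\varepsilon/3$ of the mode of its pair. With probability at least $3/4$, the set of these matrices is thus within Hausdorff distance $\varepsilon/3$ of $\M$.

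\textit{iii) Confidence.} We use the standard median trick. Repeat $O(\log\frac2{1-\beta})$ times. By Hoeffding's inequality, more than half of the runs succeed with probability at least $\beta$. Then some output is within $2\varepsilon/3$ of more than half of the outputs, and any such output is within $\varepsilon$ of $\M$. The last claim follows from $\rho(\M)\le\max_{A\in\M}\|A\|_P$ and the triangle inequality.
\end{proof}

This bound has the shape of the indirect bound of \cite{VBJ26}, without the spherical cap factor, and it comes with an identification algorithm. In exchange, the noise is amplified by $(nm)^C$. We claim no improvement for large or unbounded noise.

\section{Conclusions}\label{sec:concl}
In the sampling model of \cite{KBJT}, black-box stability analysis reduces to white-box analysis in randomized polynomial time, with no loss in the bound. The exponential sample sizes of earlier guarantees are therefore not inherent to the problem.

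Two questions remain. The efficient algorithm has a large exponent in $m$, whereas the sample-optimal one takes exponential time, and we do not know whether one algorithm can have both advantages. Our analysis also relies on the uniform law of the initial states, so the case of a single long trajectory is open.

\section*{Appendix: Gaussian Tensors and the Proof of Proposition~\ref{prop:list}}
We may assume $n\ge m$. Otherwise, append independent Gaussian coordinates to $x$ and zeros to $v$ and the $w_j$. Deleting these coordinates from the final list does not increase any distance. Set $L=\lceil\log_2m\rceil+2$.

We start with a form of the classical integral representation of Hermite polynomials.

\begin{lemma}\label{lem:shift}
Let $x,\xi\sim\mathcal N(0,I_n)$ be independent, and let $\zeta=\xi-\ii x$.

(a) For every $b\in\R^n$ and every polynomial $f$, we have $\E[e^{\ii b^Tx}f(\zeta)]=e^{-\|b\|^2/2}f(b)$.

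(b) If $f(z)=T^Tz^{\otimes s}$ for a unit vector $T\in\R^{n^s}$, then $\E|f(\zeta)|^2\le2^ss!$.
\end{lemma}
\begin{proof}
For $a\in\R^n$ we have $\E e^{\ii b^Tx+a^T\zeta}=e^{\|a\|^2/2-\|b-a\|^2/2}=e^{-\|b\|^2/2}e^{a^Tb}$. Differentiating at $a=0$ gives (a). The coordinates of $\zeta$ are independent rotation-invariant complex Gaussians. Hence the monomials $\zeta^\alpha$ of degree $s$ are orthogonal, with $\E|\zeta^\alpha|^2=2^s\alpha!$. The coefficient of $z^\alpha$ in $f$ is a sum of $s!/\alpha!$ entries of $T$, and Cauchy--Schwarz gives (b).
\end{proof}

\begin{definition}
A \emph{compression} consists of matrices $U_1\in\R^{m\times n}$ and $U_2,\dots,U_L\in\R^{m\times m^2}$, each with orthonormal rows. It defines polynomial maps by
\[
\chi_1(z)=z,\qquad \varphi_s(z)=U_s\chi_s(z),\qquad \chi_{s+1}(z)=\varphi_s(z)\otimes U_1z .
\]
It \emph{retains} a unit vector $z\in\R^n$ if $\|\varphi_L(z)\|^2\ge1/2$.
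\end{definition}

These maps can be evaluated in $(nm)^{O(1)}$ operations. By induction, each of $\chi_s(z)$ and $\varphi_s(z)$ is the image of $z^{\otimes s}$ under a real matrix with orthonormal rows. In particular, $\|\varphi_s(z)\|\le1$ for unit $z$.

\begin{lemma}\label{lem:compress}
There is an efficient procedure that, given $v$ and $r>0$, returns a compression which retains $z_j=(w_j-v)/\|w_j-v\|$ for every $j$ with $r/2\le\|w_j-v\|\le r$.
\end{lemma}
\begin{proof}
Let $t=2\sqrt L/r$, $b_j=t(w_j-v)$ and $\pi_j=p_je^{-\|b_j\|^2/2}$. The indices in the statement satisfy $\|b_j\|^2\ge L$ and $\pi_j\ge\pi_0:=e^{-2L}/m=m^{-O(1)}$.

\textit{i) Construction.} Suppose that $U_1,\dots,U_{s-1}$ have been chosen. Since $t(y-v^Tx)=b_J^Tx$, Lemma~\ref{lem:shift}(a) gives
\begin{equation}\label{eq:moment}
M_s:=\sum_j\pi_j\,\chi_s(b_j)\chi_s(b_j)^T=\E\,\mathrm{Re}\Big[e^{\ii t(y-v^Tx)}\chi_s(\zeta)\chi_s(\zeta)^T\Big],
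\end{equation}
where the transpose involves no conjugation. The sum runs over all modes, and $M_s$ is positive semidefinite of rank at most $m$. Let $\widehat M_s$ be the empirical mean of the right-hand side over $N'$ fresh observations, each with its own $\xi$. Take as rows of $U_s$ orthonormal eigenvectors for the $m$ largest eigenvalues of $\widehat M_s$.

\textit{ii) Sampling error.} We claim that $N'=n(m/\theta)^{O(1)}$ ensures, except with probability $\theta/L$,
\begin{equation}\label{eq:tol}
\|\widehat M_s-M_s\|\le\tau_s:=\pi_0L^{s-1}/8 .
\end{equation}
By Lemma~\ref{lem:shift}(b), each entry $f(\zeta)$ of $\chi_s(\zeta)\chi_s(\zeta)^T$ satisfies
\begin{equation}\label{eq:var}
\E|f(\zeta)|^2\le2^{2s}(2s)!\le(4L)^{2s}.
\end{equation}
For $s\ge2$ there are $m^4$ entries. By Markov's inequality for $\|\widehat M_s-M_s\|_F^2$, the bound \eqref{eq:tol} fails with probability at most
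\[
\frac{m^4(4L)^{2s}}{N'\tau_s^2}=\frac{64\,m^4\,16^sL^2}{N'\pi_0^2}\le\frac{m^{O(1)}}{N'} .
\]
For $s=1$, the quadratic form of one summand at a unit vector $a$ is bounded in absolute value by $|a^T\zeta|^2$, an exponential variable of mean $2$. By Bernstein's inequality, $|a^T(\widehat M_1-M_1)a|>\tau_1/2$ has probability at most $2e^{-cN'\tau_1^2}$, with $c>0$ absolute. The sphere has a $\frac14$-net of at most $9^n$ points, and the norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on that net (see \cite[Lemmas~5.2, 5.4 and Cor.~5.17]{Ver} for these three facts). So $N'=O(\tau_1^{-2}(n+\log(L/\theta)))$ is enough.

\textit{iii) Retention.} Assume \eqref{eq:tol} for all $s$. By Weyl's inequality, all but the $m$ largest eigenvalues of $\widehat M_s$ are at most $\tau_s$. Every unit vector $a\in\ker U_s$ thus has $a^TM_sa\le2\tau_s$. Let $j$ be as in the statement. Since $\chi_s$ is homogeneous of degree $s$,
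\[
(a^T\chi_s(z_j))^2\le\frac{2\tau_s}{\pi_j\|b_j\|^{2s}}\le\frac1{4L}.
\]
Therefore $\|\varphi_s(z_j)\|^2\ge\|\chi_s(z_j)\|^2-\frac1{4L}$. For $s=1$ this reads $\|U_1z_j\|^2\ge1-\frac1{4L}$. For $s\ge2$ it gives
\[
\|\varphi_s(z_j)\|^2\ge\|\varphi_{s-1}(z_j)\|^2\|U_1z_j\|^2-\tfrac1{4L}\ge\|\varphi_{s-1}(z_j)\|^2-\tfrac1{2L}.
\]
Summing over $s$ yields $\|\varphi_L(z_j)\|^2\ge1/2$.
\end{proof}

The next lemma extracts directions from a compression. It uses no observations and no separation between the retained vectors.

\begin{lemma}\label{lem:round}
Given a compression, one can draw in $(nm)^{O(1)}$ operations a random unit vector $a\in\R^n$ such that $\Pb(a^Tz\ge1/16)\ge m^{-O(1)}$ for every retained $z$.
\end{lemma}
\begin{proof}
\textit{i) The procedure.} Let $\psi_L$ be a uniformly random standard basis vector of $\R^m$. For $s=L,\dots,2$, define $\Psi_s\in\R^{m\times n}$ by
\[
p^T\Psi_sz'=\psi_s^TU_s(p\otimes U_1z')\qquad\text{for all }p\in\R^m,\ z'\in\R^n .
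\]
Then draw $g_s\sim\mathcal N(0,I_n)$ and set $\psi_{s-1}=\Psi_sg_s/\|\Psi_sg_s\|$. Since $U_s(I_m\otimes U_1)$ has orthonormal rows, $\|\Psi_s\|_F=\|\psi_s\|=1$. Finally, draw $S$ uniformly in $\{2,\dots,L\}$ and $g'\sim\mathcal N(0,I_m)$, and return $a=\Psi_S^Tg'/\|\Psi_S^Tg'\|$.

\textit{ii) Some $\Psi_s$ is large on $z$.} Fix a retained $z$, and let $q_s=|\psi_s^T\varphi_s(z)|\le1$. With probability at least $1/m$ we have $q_L\ge(2m)^{-1/2}$. Put $u_s=\Psi_s^T\varphi_{s-1}(z)$, so that
\[
q_s=|u_s^Tz|,\qquad q_{s-1}=\frac{|u_s^Tg_s|}{\|\Psi_sg_s\|}.
\]
Write $g_s=\alpha_sz+g_s^\perp$, where $\alpha_s$ is standard normal and $g_s^\perp\perp z$ is independent of it. Consider the event
\[
E_s=\big\{\alpha_s\ge8,\ \ \|\Psi_sg_s^\perp\|\le2,\ \ (u_s^Tz)(u_s^Tg_s^\perp)\ge0\big\}.
\]
Condition on the draws made before $g_s$. The second condition has probability at least $3/4$, because $\E\|\Psi_sg_s^\perp\|^2\le1$. By the symmetry $g_s^\perp\mapsto-g_s^\perp$, the last two conditions hold together with probability at least $3/8$. So $E_s$ has conditional probability at least $c_0:=\frac38\Pb(g\ge8)>0$.

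Suppose that $E_s$ occurs and that $\|\Psi_sz\|\le1/4$. Then $|u_s^Tg_s|\ge\alpha_sq_s$ and $\|\Psi_sg_s\|\le\alpha_s/4+2\le\alpha_s/2$, whence $q_{s-1}\ge2q_s$. If this happened for every $s$, starting from $q_L\ge(2m)^{-1/2}$, we would get $q_1\ge2^{L-1}(2m)^{-1/2}>1$, which is impossible. Hence, with probability at least $c_0^{L-1}/m$, some $s$ has $\|\Psi_sz\|>1/4$.

\textit{iii) Conclusion.} On that event, $S$ is such an index with probability at least $1/L$. In that case $z^T\Psi_S^Tg'\ge1/4$ with probability at least $\Pb(g\ge1)>0.15$, while $\|\Psi_S^Tg'\|>4$ with probability at most $1/16$. Altogether,
\[
\Pb(a^Tz\ge1/16)\ge\frac{0.08\,c_0^{L-1}}{mL}=m^{-O(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
Compute a compression by Lemma~\ref{lem:compress}, with failure probability $\theta/2$. Draw $m^{O(1)}\log(2m/\theta)$ independent vectors $a$ by Lemma~\ref{lem:round}. Return $v$ together with all the points $v+\frac r{32}a$.

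If $\|w_j-v\|<r/2$, then $v$ itself is within $\lambda r$ of $w_j$. Except with probability $\theta$, every $j$ with $r/2\le\|w_j-v\|\le r$ has $a^Tz_j\ge1/16$ for one of the vectors drawn. For that vector,
\[
\Big\|w_j-v-\frac r{32}a\Big\|^2\le r^2-2\cdot\frac r2\cdot\frac r{32}\cdot\frac1{16}+\frac{r^2}{1024}=\lambda^2r^2.\qedhere
\]
\end{proof}

\end{document}
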